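# Lossless Cayley expanders of constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $d$ we construct an explicit infinite family of $d$-regular Cayley graphs of groups $\mathrm{SL}_2(\mathbb F_q)$ in which every set $S$ of density at most $d^{-1-\delta}$ has at least $(d-d^{1-\Omega(\delta)})|S|$ neighbours. To our knowledge, bounded-degree vertex-transitive lossless expanders were not previously known to exist. Even ignoring symmetry, the construction gives explicit undirected graphs with expansion $(1-\varepsilon)d$ and degree polynomial in $1/\varepsilon$, where earlier constructions need exponential degree.

## 1. Introduction

A family of $d$-regular graphs has *vertex expansion* $\gamma$ if, for some $\eta>0$, every set $S$ containing at most an $\eta$ fraction of the vertices has at least $\gamma|S|$ neighbours. Expansion $(1-\varepsilon)d$, with $\varepsilon\to0$ as $d\to\infty$, is called *lossless*. Random regular graphs are lossless, but they have no symmetry. We ask whether Cayley graphs can be lossless. Equivalently, are there arbitrarily large finite groups $G$, with symmetric subsets $A$ of bounded size, such that
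$$|SA|\ge(1-\varepsilon)|A||S|\qquad\text{whenever }|S|\le\eta|G|\,?$$

### Previous results

**Cayley graphs.** Kahale [Kah95] proved that Ramanujan graphs have expansion arbitrarily close to $d/2$, and that eigenvalues alone give no more. As far as we know, for large $d$ this was the best bound for any vertex-transitive family, explicit or not. Number-theoretic Ramanujan Cayley graphs were widely expected to be lossless, but Kamber and Kaufman [KK22] showed that some of them have expansion only $d/2$. Their conjecture that the Lubotzky–Phillips–Sarnak graphs are lossless remains open. Becker [Bec16], answering a question of Kaufman, constructed Cayley graphs with the weaker unique-neighbour property.

**Explicit graphs without transitivity.** One-sided bipartite lossless expanders were constructed in [CRVW02], and later in [Gol23, CRT23]. Two-sided ones of unbounded degree appear in [CGRZ24]. For constant degree, expansion $(3/5-\varepsilon)d$ was reached in [HLMOZ24]. Hsieh, Lubotzky, Mohanty, Reiner and Zhang [HLMRZ25] then achieved $(1-\varepsilon)d$, and a full-rank variant over $2$-groups was given in [AIRT26].

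The last two constructions carry a free group action with many orbits. The orbits are indexed by the vertices of a random-like gadget found by exhaustive search. Their analysis uses cubical complexes of dimension about $\varepsilon^{-2}$, and needs degree at least exponential in $1/\varepsilon$.

### New results

**Theorem 1.** There is an absolute constant $c>0$ with the following property. For every $\delta\in(0,1]$ and every integer $d\ge d_0(\delta)$ there is a prime power $Q$ such that, for every sufficiently large prime $D$, the group $G=\mathrm{SL}_2(\mathbb F_{Q^D})$ has a symmetric generating set $A\not\ni1$ of size $d$ satisfying
$$|SA|\ \ge\ \bigl(d-d^{\,1-c\delta}\bigr)|S|\qquad\text{for all }S\subseteq G\text{ with }|S|\le d^{-1-\delta}|G|.$$
For fixed $d$ and $\delta$, the set $A$ is computable deterministically in time polynomial in $\log|G|$.

Thus lossless Cayley expanders exist, and degree $\mathrm{poly}(1/\varepsilon)$ suffices. The range of set sizes is nearly optimal, since lossless expansion is impossible beyond density about $1/d$.

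**Corollary 2.** Let $G$ and $A$ be as in Theorem 1.

1. The same bound holds in the Schreier multigraph of every transitive action of $G$, for example on $\mathrm{PSL}_2(\mathbb F_{Q^D})$ or on the projective line.
2. If $d=abk$, there is an explicit $(bk,ak)$-biregular bipartite graph on which $G$ acts freely with $a+b$ orbits, with the following property. Every set of at most $d^{-1-\delta}|G|$ vertices on either side expands by at least $1-ab\,d^{-c\delta}$ times its degree.

The constant $c$ is small and we do not compute it. We do not reach the expansion $d-O(1)$ of random graphs.

### Method

Kaufman and Lubotzky [KL12] obtained transitive good LDPC codes from an edge-transitive Ramanujan graph. At each vertex they placed an algebraic local code invariant under the vertex stabilizer. We apply this idea to expanders built from local gadgets, as in [AC02, Gol23, CRT23, HMMP24].

Our base is a $p$-partite hypergraph whose hyperedges are the elements of $G$. Its vertices are the cosets of $p$ unipotent subgroups $V_\beta\cong(\mathbb F_Q,+)$. Any two parts span an edge-transitive $Q$-regular graph with nontrivial eigenvalues at most $2\sqrt Q$ in absolute value. The gadget is the multiplicity-code expander of Kalev and Ta-Shma [KT22]. It is linear, and hence invariant under the stabilizer $V_\beta$.

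An edge of our Cayley graph enters a gadget of type $\beta$ with evaluation point $\alpha$. It leaves through a gadget of type $\alpha$ with evaluation point $\beta$. This exchange makes the generating set symmetric, and it avoids the collisions $ab=ba$ that a single abelian gadget would create.

Collisions between different types are controlled by a Bourgain–Gamburd estimate [BG08] that saves a power of $Q$. The division into heavy and light cosets, followed by a collision count, follows the outline of [HMMP24, HLMRZ25].

## 2. Preliminaries

### Angles between subgroups

For a subgroup $H$ of a finite group $G$, let $P_H$ be the orthogonal projection of $\ell^2(G)$ onto the functions constant on each coset $xH$. Put
$$\lambda(H,K)=\|P_HP_K-P_G\|.$$
This is the maximum of $|\langle\varphi,\psi\rangle|$ over mean-zero unit vectors with $\varphi$ right $H$-invariant and $\psi$ right $K$-invariant. It is unchanged by automorphisms of $G$. If $Y=YH$ and $Y'=Y'K$, then
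$$|Y\cap Y'|\le \frac{|Y||Y'|}{|G|}+\lambda(H,K)\sqrt{|Y||Y'|}.\tag{1}$$
All cosets below are left cosets. A probability measure $\nu$ acts on functions by $\varphi\mapsto\sum_g\nu(g)\varphi(\,\cdot\,g)$.

### Quoted results

In (B) and (C), $G=\mathrm{SL}_2(\mathbb F_q)$ and the characteristic is at least $7$.

**(A) The Ramanujan bound** (Drinfeld [Dri88]; in this form, Morgenstern [Mor94]). Let $\mathcal T$ be the $(Q+1)$-regular Bruhat–Tits tree of $\mathbb F_Q((1/T))$. Let $\Delta\le\mathrm{SL}_2(\mathbb F_Q[T])$ contain a principal congruence subgroup. Give the $\Delta$-invariant functions on vertices the norm
$$\|\varphi\|^2=\sum_{x\in\Delta\backslash\mathcal T}|\varphi(x)|^2/|\Delta_x|.$$
Then the adjacency operator has norm at most $2\sqrt Q$ on the orthogonal complement of the indicators of the two colour classes of $\mathcal T$. (The case of principal congruence subgroups implies the general case, by pulling functions back.)

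**(B) Subgroups and representations** (Dickson and Frobenius; see [Suz82, Tao15]). Every proper subgroup of $G$ has a subgroup of index at most $120$ that either has a common eigenvector over $\overline{\mathbb F}_q$, or has all its traces in one proper subfield of $\mathbb F_q$. Every nontrivial complex representation of $G$ has dimension at least $(q-1)/2$.

**(C) The product theorem** ([Din11, BGT11, PS16], extending [Hel08]). There is an absolute $\varepsilon_0\in(0,1]$ such that every generating set $Y$ of $G$ satisfies $|Y^3|\ge\varepsilon_0\min(|Y|^{1+\varepsilon_0},|G|)$.

**(D) The weighted Balog–Szemerédi–Gowers lemma** ([BG08]; see [Tao15]). There is an absolute $C$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group, let $K\ge2$, and suppose $\|\nu*\nu\|_2\ge\|\nu\|_2/K$. Then there are a set $Y$ and an element $g$ with
$$|Y|\le K^C\|\nu\|_2^{-2},\qquad |Y^3|\le K^C|Y|,\qquad \nu(gY)\ge K^{-C}.$$

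**(E) Trees and amenability** (see [Kes59, BHV08]). The adjacency operator of the $k$-regular tree has norm $2\sqrt{k-1}$. If $M$ is an amenable subgroup of a discrete group $\Lambda$, then $\ell^2(\Lambda/M)$ is weakly contained in $\ell^2(\Lambda)$. Consequently, a symmetric probability measure $\mu$ with operator norm $\rho$ on $\ell^2(\Lambda)$ satisfies $\mu^{*j}(M)\le\rho^j$ for all $j$.

### The group

Let $p\ge7$ be prime, let $N\ge2$, and let $D>\max(N,200)$ be prime. Put $Q=p^N$ and $q=Q^D$. Inside $E=\mathbb F_q$ choose $\theta$ and $\tau$ with
$$F:=\mathbb F_Q=\mathbb F_p(\theta),\qquad \mathbb F_{p^D}=\mathbb F_p(\tau),$$
and set
$$t=\frac1{\tau-\theta},\qquad G=\mathrm{SL}_2(E).$$
Since $\gcd(N,D)=1$, both $\tau$ and $t$ have degree $D$ over $F$. So does $t^2$, because $D$ is odd.

For $b\in F$ and $\beta\in\mathbb F_p$ define
$$u(b)=\begin{pmatrix}1&tb\\0&1\end{pmatrix},\quad v(b)=\begin{pmatrix}1&0\\tb&1\end{pmatrix},\quad \sigma_\beta=\begin{pmatrix}1&0\\\beta&1\end{pmatrix},\quad u_\beta(b)=\sigma_\beta u(b)\sigma_\beta^{-1}.$$
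Suppose $a=\beta'-\beta\ne0$. Conjugation by $\left(\begin{smallmatrix}1&-1/a\\0&1\end{smallmatrix}\right)\sigma_\beta^{-1}$ sends $u_\beta(b)$ to $u(b)$ and $u_{\beta'}(b)$ to $v(-a^2b)$. Hence, for all $\mathbb F_p$-subspaces $B,B'\subseteq F$,
$$\lambda\bigl(u_\beta(B),u_{\beta'}(B')\bigr)=\lambda\bigl(u(B),v(B')\bigr)\qquad(\beta\ne\beta').\tag{2}$$

## 3. Two spectral estimates

### 3.1 The whole field

We restrict (A) to a finite edge-transitive subgraph, in the manner of [Mor95].

**Proposition 3.** $\lambda(u(F),v(F))\le2Q^{-1/2}$.

*Proof.* Conjugation by $\mathrm{diag}(1,t)$ turns the two subgroups into
$$U=\begin{pmatrix}1&F\\0&1\end{pmatrix},\qquad V=\begin{pmatrix}1&0\\t^2F&1\end{pmatrix}.$$
Let $\Gamma\le\mathrm{SL}_2(F[T])$ consist of the matrices that are upper unitriangular modulo $T$. Let $\pi:\Gamma\to G$ be the substitution $T\mapsto t^2$. Its image contains all upper and lower unitriangular matrices over $E$, so $\pi$ is onto. Its kernel $\Delta$ contains the principal congruence subgroup of level $Tf$, where $f$ is the minimal polynomial of $t^2$ over $F$.

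Let $O=F[[1/T]]$. Consider the vertex $o=[O\oplus O]$ of $\mathcal T$ and its neighbours $o_+=[TO\oplus O]$ and $o_-=[O\oplus TO]$. Their stabilizers in $\Gamma$ are
$$\Gamma_o=\begin{pmatrix}1&F\\0&1\end{pmatrix},\qquad \Gamma_{o_+}=\begin{pmatrix}1&F+FT\\0&1\end{pmatrix},\qquad \Gamma_{o_-}=\begin{pmatrix}1&0\\FT&1\end{pmatrix}.$$
The last two have different orders, so $o_+\notin\Gamma o_-$. The group $\Gamma_o$ fixes $o_+$ and permutes the other $Q$ neighbours of $o$ simply transitively. The map $\pi$ sends $\Gamma_o$ and $\Gamma_{o_-}$ isomorphically onto $U$ and $V$. Therefore
$$\Delta\backslash\Gamma o=G/U,\qquad \Delta\backslash\Gamma o_-=G/V,$$
and these vertices have trivial stabilizers in $\Delta$.

Let $\varphi,\psi\in\ell^2(G)$ have mean zero and be right invariant under $U$ and $V$ respectively. Define $\tilde\varphi(\gamma o)=\varphi(\pi\gamma)$ and $\tilde\psi(\gamma o_-)=\psi(\pi\gamma)$, and extend both by zero. Each is supported on one colour class and is orthogonal to both colour indicators. Moreover,
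$$\|\tilde\varphi\|^2=\|\varphi\|^2/Q,\qquad \|\tilde\psi\|^2=\|\psi\|^2/Q.$$

The adjacency operator $\mathcal A$ satisfies $(\mathcal A\tilde\psi)(\gamma o)=Q\,(P_U\psi)(\pi\gamma)$. Hence $\langle\mathcal A\tilde\psi,\tilde\varphi\rangle=\langle\psi,\varphi\rangle$. By (A), this has absolute value at most $2Q^{-1/2}\|\psi\|\|\varphi\|$. ∎

### 3.2 Small subspaces

**Proposition 4.** For every $\gamma\in(0,1]$ there are $c(\gamma)>0$ and $Q_0(\gamma)$, independent of $p$, $N$ and $D$, with the following property. If $Q\ge Q_0(\gamma)$ and $B,B'\subseteq F$ are $\mathbb F_p$-subspaces with $|B|=|B'|\ge Q^\gamma$, then
$$\lambda(u(B),v(B'))\le Q^{-c(\gamma)}.$$

We use the method of [BG08]; see [Bra16] for an earlier function-field version. The independence from $N$ is essential later, so we give the details.

**Lemma 5.** For each $\kappa>0$ there is $\kappa'>0$ such that the following holds for $q\ge q_0(\kappa)$. Let $\nu$ be a symmetric probability measure on $G$ with $\nu(gH)\le|G|^{-\kappa}$ for all $g$ and all proper subgroups $H$. Then $\nu$ has operator norm at most $|G|^{-\kappa'}$ on mean-zero functions.

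*Proof.* The measures $\nu_j=\nu^{*2^j}$ satisfy the same hypothesis, and $\|\nu_j\|_2$ is nonincreasing. Define $\eta$ by $C\eta=\min(\varepsilon_0\kappa/4,\,1/40)$.

Suppose that $\|\nu_j\|_2^2\ge|G|^{-0.9}$ and $\|\nu_{j+1}\|_2\ge|G|^{-\eta}\|\nu_j\|_2$. Apply (D) with $K=|G|^\eta$. Since $\nu_j(gY)\ge|G|^{-C\eta}>|G|^{-\kappa}$, the set $Y$ generates $G$. Since points have mass at most $|G|^{-\kappa}$, we have $|Y|\ge|G|^{3\kappa/4}$. On the other hand,
$$|Y^3|\le|G|^{0.95}\qquad\text{and}\qquad |Y^3|\le|G|^{\varepsilon_0\kappa/4}|Y|.$$
This contradicts (C) for large $q$.

It follows that $\|\nu_J\|_2^2\le|G|^{-0.9}$ for $J=\lceil1/\eta\rceil$. By (B), each eigenvalue $\zeta$ of $\nu$ on mean-zero functions has multiplicity at least $(q-1)/2\ge|G|^{0.3}$. Taking the trace of $\nu_J*\nu_J$ gives
$$|G|^{0.3}|\zeta|^{2^{J+1}}\le|G|\,\|\nu_J\|_2^2\le|G|^{0.1}.$$
So $\kappa'=0.2/2^{J+1}$ works. ∎

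The next lemma explains our choice of $t$.

**Lemma 6.** If $f\in F[T]$ has degree less than $D/2$ and $f(t)$ lies in a proper subfield of $E$, then $f$ is constant.

*Proof.* Suppose $r=\deg f\ge1$. Some automorphism $\rho$ of $E$ of prime order fixes $f(t)$. If its order is $D$, then $f(t)\in F$. This is impossible, because $t$ has degree $D>r$ over $F$.

Otherwise the order divides $N$. Then $\rho$ fixes $\tau$ and sends $\theta$ to some $\theta'\in F\setminus\{\theta\}$. So the equation
$$f\Bigl(\frac1{Z-\theta}\Bigr)=f^\rho\Bigl(\frac1{Z-\theta'}\Bigr)$$
holds at $Z=\tau$. Clearing denominators gives a polynomial equation over $F$ of degree at most $2r<D$. Hence the equation holds identically in $Z$. But only its left side has a pole at $\theta$. ∎

*Proof of Proposition 4.* Let $\tilde u(b),\tilde v(b)\in\mathrm{SL}_2(F[T])$ be defined like $u(b),v(b)$, with $T$ in place of $t$. Let $\Lambda=\langle\tilde u(B),\tilde v(B')\rangle$, and let $\pi:\Lambda\to G$ be the substitution $T\mapsto t$. Every element of $\Lambda$ is congruent to $I$ modulo $T$.

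An alternating product of $k\ge1$ nontrivial factors has a nonzero coefficient of $T^k$. So $\Lambda=\tilde u(B)*\tilde v(B')$, and the coset graph of the two factors is the $|B|$-regular tree.

Let $\mu$ be the law of $\tilde u(b_1)\tilde v(b')\tilde u(b_2)$ for independent uniform $b_1,b_2\in B$ and $b'\in B'$. It is symmetric. By (E), the product of the two averaging projections on $\ell^2(\Lambda)$ has norm at most $2/\sqrt{|B|}$. So $\mu$ has norm at most $4/|B|$, and
$$\mu^{*j}(M)\le(4/|B|)^j\qquad\text{for every solvable }M\le\Lambda.\tag{3}$$

Put $\ell=\lfloor D/100\rfloor\ge D/200$ and $\nu=\pi_*\mu^{*\ell}$. Let $H<G$ be proper, and let $H_0\le H$ be the subgroup given by (B). Put
$$\Sigma=\operatorname{supp}(\mu^{*2\ell})\cap\pi^{-1}(H_0).$$
This set contains $I$, and its matrices have entries of degree at most $6\ell$. We claim that any $w_1,\dots,w_4\in\Sigma^3$ are linearly dependent over $F(T)$.

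* Suppose $H_0$ has a common eigenvector. Then the four matrices $\pi(w_i)$ are linearly dependent. The $4\times4$ determinant formed from the entries of the $w_i$ has degree at most $72\ell<D$ and vanishes at $t$. Hence it is zero.
* Suppose the traces of $H_0$ lie in a proper subfield. Each polynomial $\operatorname{tr}(w_iw_j)$ has degree at most $36\ell<D/2$, so it is constant by Lemma 6. Its value at $T=0$ is $2$. Thus the Gram matrix of the $w_i$ for the nondegenerate trace form is singular, and the $w_i$ are not a basis of the matrix algebra.

The spans of $\{I\}\subseteq\Sigma\subseteq\Sigma^2\subseteq\cdots$ grow strictly until they stabilize. So $\Sigma^3$ spans the $F(T)$-algebra generated by $\Sigma$, and by the claim this algebra has dimension at most $3$. By Burnside's theorem, $\Sigma$ has a common eigenvector over $\overline{F(T)}$. It therefore generates a solvable group.

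By symmetry of $\nu$ and (3), for every $g\in G$,
$$\nu(gH_0)^2\le(\nu*\nu)(H_0)=\mu^{*2\ell}(\Sigma)\le(4/|B|)^{2\ell}.$$
We have $|G|\le Q^{3D}\le Q^{600\ell}$. Hence, once $Q^{\gamma/2}\ge480$,
$$\nu(gH)\le120\,(4Q^{-\gamma})^\ell\le Q^{-\gamma\ell/2}\le|G|^{-\gamma/1200}.$$

Apply Lemma 5 with $\kappa=\gamma/1200$. The operator of $\nu$ is $(P_{u(B)}P_{v(B')}P_{u(B)})^\ell$. Its norm on mean-zero functions is $\lambda^{2\ell}$, where $\lambda=\lambda(u(B),v(B'))$. Thus
$$\lambda^{2\ell}\le|G|^{-\kappa'}\le Q^{-2\ell\kappa'},$$
and we take $c(\gamma)=\kappa'$. ∎

## 4. Two combinatorial lemmas

**Lemma 7.** Let $H_\beta\le G$, for $\beta\in\mathbb F_p$, satisfy $\lambda(H_\beta,H_{\beta'})\le\lambda$ whenever $\beta\ne\beta'$, where $\lambda>0$. Let $|S|\le\lambda^2|G|$. Call a coset $xH_\beta$ *heavy* if
$$|S\cap xH_\beta|>p^2\lambda|H_\beta|,$$
and *light* otherwise. Then $xH_\beta$ is heavy for at most $2|S|$ pairs $(x,\beta)\in S\times\mathbb F_p$.

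*Proof.* Let $Y_\beta$ be the union of the heavy cosets of $H_\beta$. Then $|Y_\beta|\le|S|/(p^2\lambda)\le\lambda|G|$. By (1), $|Y_\beta\cap Y_{\beta'}|\le2|S|/p^2$ for $\beta\ne\beta'$. By inclusion–exclusion,
$$\sum_\beta|S\cap Y_\beta|\le|S|+\binom p2\frac{2|S|}{p^2}\le2|S|.\qquad∎$$

The second lemma is a form of the theorem of Kalev and Ta-Shma [KT22]. We include a proof, following their method.

**Lemma 8.** Let $1\le n\le M\le p$ and $m\ge1$ be integers, and put $\xi=2M^2p^{-1/(n+1)}$. Let $\mathcal S$ be a set of at most $mp^{n-1}$ polynomials of degree less than $M$ in $\mathbb F_p[z]$. Then one can mark at most $\xi p|\mathcal S|$ pairs $(f,\alpha)\in\mathcal S\times\mathbb F_p$ so that the following holds. For every $\alpha$, each residue class modulo $(z-\alpha)^n$ contains at most $m$ polynomials $f\in\mathcal S$ with $(f,\alpha)$ unmarked.

*Proof.* By splitting $\mathcal S$ into $m$ parts we may assume $m=1$. We may also assume $\xi<1$, since otherwise we mark every pair. Put $h=\lfloor p^{n/(n+1)}\rfloor+1$. Then
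$$hM^2\le\xi p<p,\qquad h^{n+1}>p|\mathcal S|.$$
For $R\in\mathbb F_p[z,y_0,\dots,y_{n-1}]$ write $R[f]=R(z,f,f',\dots,f^{(n-1)})$. If $R$ has degree less than $h$ in each variable and $f\in\mathcal S$, then $\deg R[f]\le hM^2$.

By counting dimensions, there is a nonzero such polynomial $R_0$ with $R_0[f](\alpha)=0$ for all $(f,\alpha)\in\mathcal S\times\mathbb F_p$. Since $\deg R_0[f]<p$, we get $R_0[f]=0$ for all $f\in\mathcal S$.

As long as $R_j$ involves some variable $y_i$, take the largest such $i$ and put $R_{j+1}=\partial R_j/\partial y_i$. This is nonzero because $h<p$. The sequence ends in a nonzero polynomial in $z$ alone. So for each $f\in\mathcal S$ there is a least $j(f)\ge1$ with $R_{j(f)}[f]\ne0$. Mark $(f,\alpha)$ if $R_{j(f)}[f](\alpha)=0$. Each $f$ receives at most $hM^2\le\xi p$ marks.

Suppose that $f\ne g$ are congruent modulo $(z-\alpha)^n$, and that both are unmarked at $\alpha$. Then $R_j[f](\alpha)=R_j[g](\alpha)$ for all $j$, so $j(f)=j(g)=:j$. Let $y_i$ be the last variable occurring in $R_{j-1}$.

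Let $w=f-g$ vanish at $\alpha$ to order exactly $r$, so that $n\le r<p$. For $l\le i$, the derivative $w^{(l)}$ vanishes at $\alpha$ to order exactly $r-l\ge1$. Taylor expansion gives
$$0=R_{j-1}[f]-R_{j-1}[g]\equiv R_j[g]\,w^{(i)}\pmod{(z-\alpha)^{r-i+1}}.$$
Indeed, the other linear terms and all higher terms vanish to order at least $r-i+1$. But $R_j[g](\alpha)\ne0$, and $w^{(i)}$ has order exactly $r-i$. This is a contradiction. ∎

## 5. The construction

### Constants

Let $c(\cdot)$ be the function of Proposition 4. Fix the following absolute constants, in this order:

* an integer $L\ge1$ with $(2L+1)\,c(1/2)\ge2$;
* an even integer $e\ge12$ with $(2L+1)\,e\,c\bigl(\tfrac1{2L+1}\bigr)\ge3$;
* $n=Le$ and $N=2n+e=(2L+1)e$.

Let $p\ge N$ be a prime large enough that Proposition 4 applies with $\gamma=1/2$ and with $\gamma=1/(2L+1)$. Let $D>\max(N,200)$ be any prime.

### Generators

For $k\le N$ let $B_k\subseteq F$ be the $\mathbb F_p$-span of $1,\theta,\dots,\theta^{k-1}$. For distinct $\alpha,\beta\in\mathbb F_p$ put
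$$g_{\beta\alpha}=\sigma_\beta\begin{pmatrix}(\theta-\alpha)^{n/2}&0\\0&(\theta-\alpha)^{-n/2}\end{pmatrix},\qquad A_{\beta\alpha}=g_{\beta\alpha}\,u(B_e)\,g_{\alpha\beta}^{-1},$$
and let
$$A_0=\bigcup_{\beta\ne\alpha}A_{\beta\alpha}.$$
Since $A_{\beta\alpha}^{-1}=A_{\alpha\beta}$, the set $A_0$ is symmetric.

The union is disjoint. To see this, put $k_{\beta\alpha}=g_{\beta\alpha}g_{\alpha\beta}^{-1}\in\mathrm{SL}_2(F)$. Every element of $A_{\beta\alpha}$ lies in $k_{\beta\alpha}+t\,\mathrm{Mat}_2(F)$, and so determines $k_{\beta\alpha}$. The upper left entry of $k_{\beta\alpha}$ is $\bigl((\theta-\alpha)/(\theta-\beta)\bigr)^{n/2}$. Since $n<N$, unique factorization in $\mathbb F_p[z]$ shows that this entry determines $(\beta,\alpha)$. Hence
$$|A_0|=p^{e+1}(p-1),$$
independently of $D$.

**Theorem 9.** Put $\varepsilon=9N^2p^{-1/(n+1)}$. Every $S\subseteq G$ with $|S|\le p^{-N}|G|$ satisfies
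$$|SA_0|\ge(1-\varepsilon)|A_0||S|.$$

*Proof.* Define subgroups $X_{\beta\alpha}\le W_\beta\le V_\beta$ and $Z_{\beta\alpha}\le V_\beta$ by
$$V_\beta=u_\beta(F),\qquad W_\beta=u_\beta(B_{n+e}),\qquad X_{\beta\alpha}=u_\beta\bigl((\theta-\alpha)^nB_e\bigr),$$
$$Z_{\beta\alpha}=u_\beta\bigl((\theta-\beta)^{-n}(\theta-\alpha)^nB_{n+e}\bigr).$$
The identity $g_{\beta\alpha}u(b)g_{\beta\alpha}^{-1}=u_\beta((\theta-\alpha)^nb)$ gives
$$A_{\beta\alpha}=X_{\beta\alpha}k_{\beta\alpha}=k_{\beta\alpha}X_{\alpha\beta},\qquad k_{\beta\alpha}W_\alpha k_{\beta\alpha}^{-1}=Z_{\beta\alpha}.\tag{4}$$

We have $|B_{n+e}|\ge Q^{1/2}$ and $|B_e|=Q^{1/(2L+1)}$. So for $\beta\ne\beta'$, equation (2) and Propositions 3 and 4 give
$$\lambda(V_\beta,V_{\beta'})\le2p^{-N/2},\qquad \lambda(W_\beta,W_{\beta'})\le p^{-2e}\le p^{-e-3},\qquad \lambda(X_{\beta\alpha},X_{\beta'\alpha'})\le p^{-3}.\tag{5}$$

There are $p(p-1)|S|$ triples $(x,\beta,\alpha)$ with $x\in S$ and $\beta\ne\alpha$. We delete a few of them, and then show that the remaining sets $xA_{\beta\alpha}$ are almost disjoint. Put
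$$m=p^{e/2+4},\qquad \xi=2N^2p^{-1/(n+1)}.$$

**Step 1: heavy cosets.** Apply Lemma 7 to the groups $V_\beta$ with $\lambda=2p^{-N/2}$, and to the groups $W_\beta$ with $\lambda=p^{-e-3}$. Its size hypothesis holds in both cases, since $N\ge2e+6$.

Delete $(x,\beta,\alpha)$ if $xV_\beta$ or $xW_\beta$ is heavy. This deletes at most $4p|S|$ triples. Light cosets satisfy
$$|S\cap xW_\beta|\le p^{n-1},\qquad |S\cap xV_\beta|\le2p^{n+e/2+2}\le mp^{n-1}.$$

**Step 2: light cosets of $W_\beta$.** In each light coset of $W_\beta$ choose a base point $x_0$. Identify the coset with the polynomials of degree less than $n+e$ by
$$f\longmapsto x_0\,u_\beta(f(\theta)).$$
Residue classes modulo $(z-\alpha)^n$ become cosets of $X_{\beta\alpha}$. Apply Lemma 8, with $1$ in place of $m$, to the part of $S$ in this coset. Delete $(x,\beta,\alpha)$ whenever $(x,\alpha)$ is marked. Over all $\beta$ and all light cosets, this deletes at most $\xi p^2|S|$ triples.

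**Step 3: light cosets of $V_\beta$.** Identify each light coset $x_0V_\beta$ with the polynomials of degree less than $N$ by
$$f\longmapsto x_0\,u_\beta\bigl((\theta-\beta)^{-n}f(\theta)\bigr).$$
Since $N-n=n+e$, residue classes modulo $(z-\alpha)^n$ become cosets of $Z_{\beta\alpha}$. Apply Lemma 8 with our value of $m$, and delete the marked triples. This deletes at most $\xi p^2|S|$ more.

Let $S_{\beta\alpha}$ be the set of $x$ for which $(x,\beta,\alpha)$ survives. We have shown:

* **(a)** $\sum_{\beta\ne\alpha}|S_{\beta\alpha}|\ge\bigl(p(p-1)-4p-2\xi p^2\bigr)|S|$.
* **(b)** Each coset of $X_{\beta\alpha}$ contains at most one point of $S_{\beta\alpha}$.
* **(c)** Each coset of $Z_{\beta\alpha}$ contains at most $m$ points of $S_{\beta\alpha}$.

**Step 4: counting collisions.** Put $Y_{\beta\alpha}=S_{\beta\alpha}A_{\beta\alpha}\subseteq SA_0$. Call the sets $xA_{\beta\alpha}$, for $x\in S_{\beta\alpha}$, the *blocks* of $Y_{\beta\alpha}$. By (4) and (b) they are disjoint, so
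$$|Y_{\beta\alpha}|=p^e|S_{\beta\alpha}|.$$
Each block is a coset $xk_{\beta\alpha}X_{\alpha\beta}$, and hence lies in a single coset of $W_\alpha$. By (4), the blocks of $x$ and $x'$ lie in the same coset of $W_\alpha$ exactly when $x^{-1}x'\in Z_{\beta\alpha}$. So by (c), each coset of $W_\alpha$ contains at most $m$ blocks of $Y_{\beta\alpha}$.

*Pairs with the same $\alpha$.* Let $\beta\ne\beta'$. No nonzero polynomial of degree less than $n+e\le2n$ is divisible by both $(z-\beta)^n$ and $(z-\beta')^n$. Hence $X_{\alpha\beta}\cap X_{\alpha\beta'}=\{1\}$. A block of $Y_{\beta\alpha}$ therefore meets each block of $Y_{\beta'\alpha}$ in at most one point, and it meets at most $m$ of them. So
$$|Y_{\beta\alpha}\cap Y_{\beta'\alpha}|\le m|S|.$$
All such pairs together contribute at most $p^3m|S|\le p^{e+1}|S|$, because $e\ge12$.

*Pairs with $\alpha\ne\alpha'$.* The sets $Y_{\beta\alpha}$ and $Y_{\beta'\alpha'}$ are unions of cosets of $X_{\alpha\beta}$ and $X_{\alpha'\beta'}$ respectively. Each has at most $p^e|S|$ elements. By (1) and (5),
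$$|Y_{\beta\alpha}\cap Y_{\beta'\alpha'}|\le(p^{e-N}+p^{-3})\,p^e|S|\le2p^{e-3}|S|.$$
There are at most $p^4/2$ such unordered pairs, so they contribute at most $p^{e+1}|S|$.

By inclusion–exclusion and (a),
$$|SA_0|\ \ge\ \sum_{\beta\ne\alpha}|Y_{\beta\alpha}|-2p^{e+1}|S|\ \ge\ |A_0||S|-\Bigl(\frac6p+2\xi\Bigr)p^{e+2}|S|.$$
Finally, $p^{e+2}\le2|A_0|$ and $12/p+4\xi\le\varepsilon$. ∎

Fixing a large $p$ and letting $D\to\infty$ already gives lossless Cayley expanders. It remains to obtain every large degree and the larger range of set sizes.

## 6. Proofs of Theorem 1 and Corollary 2

For $\Omega\subseteq G\times G$ define its *defect* by
$$\operatorname{def}(\Omega)=|\Omega|-|\{xa:(x,a)\in\Omega\}|.$$
Passing to a subset of $\Omega$ cannot increase the defect.

*Proof of Theorem 1.* Put $j=\lceil2N/\delta\rceil\le3N/\delta$ and $r=p^{e+1}(p-1)/2$. Given a large $d$, let $p$ be the least prime with $r^j\ge d+2$. By Bertrand's postulate, $r^j\le C_\delta d$ for a constant $C_\delta$. Since $p\le r$, for large $d$ we have
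$$2r^{j-1}p^N\le(r^j)^{1+\delta/2}\le d^{1+\delta}.\tag{6}$$
Take $D$ large enough that also $(q-1)/2\ge d^{1+\delta}$.

Order $\mathbb F_p$, and split $A_0$ into $A_+=\bigcup_{\beta<\alpha}A_{\beta\alpha}$ and $A_-=A_+^{-1}$. These sets are disjoint, and each has size $r$.

Let $|S|\le d^{-1-\delta}|G|$. Put
$$S_i^\pm=S(A_\pm)^i,\qquad Y_i=S_i^+\cup S_i^-,\qquad s_i=|S_i^+|+|S_i^-|.$$
For $i<j$, inequality (6) gives $|Y_i|\le2r^i|S|\le p^{-N}|G|$. So Theorem 9 yields $\operatorname{def}(Y_i\times A_0)\le2\varepsilon rs_i$. The subset $(S_i^+\times A_+)\cup(S_i^-\times A_-)$ has $rs_i$ elements, and its set of products is $Y_{i+1}$. Therefore
$$s_{i+1}\ge|Y_{i+1}|\ge(1-2\varepsilon)\,rs_i.$$

Let $A'=(A_+)^j\cup(A_-)^j$. This set is symmetric and has at most $2r^j$ elements. Since $s_0=2|S|$,
$$|SA'|=|Y_j|\ge(1-2j\varepsilon)\,2r^j|S|,\qquad\text{and so}\qquad \operatorname{def}(S\times A')\le4j\varepsilon r^j|S|.$$
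For large $d$, taking $S=\{1\}$ shows that $|A'|\ge r^j\ge d+2$.

The only self-inverse elements of $G$ are $\pm I$. Let $A$ consist of any $\lfloor d/2\rfloor$ inverse pairs from $A'\setminus\{\pm I\}$, together with $-I$ if $d$ is odd. Then $|A|=d$ and
$$d|S|-|SA|\le(4j\varepsilon C_\delta d+1)|S|.$$
Since $p^{(e+2)j}\ge d$, we have
$$\varepsilon\le9N^2d^{-2c\delta},\qquad\text{where}\quad c=\frac1{6N(n+1)(e+2)}.$$
Hence $4j\varepsilon C_\delta d+1\le d^{1-c\delta}$ for $d\ge d_0(\delta)$. This is the claimed expansion.

By (B), a proper subgroup of $G$ has index at least $(q-1)/2\ge d^{1+\delta}$. If $\langle A\rangle$ were proper, the set $S=\langle A\rangle$ would violate the expansion bound. So $A$ generates $G$.

For fixed $d$ and $\delta$, constructing $A$ requires an irreducible polynomial of degree $D$ over $\mathbb F_p$ and a bounded number of operations in $E$. Such a polynomial can be found deterministically in time polynomial in $p$ and $D$ [Sho90]. ∎

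*Proof of Corollary 2.* For (1), pull a subset of $H\backslash G$ back to $G$. This preserves density and commutes with right multiplication by $A$.

For (2), partition $A$ into sets $A_{il}$ of size $k$, for $i\in[a]$ and $l\in[b]$. Join $(x,i)\in G\times[a]$ to $(xg,l)\in G\times[b]$ for every $g\in A_{il}$. The group $G$ acts freely by left multiplication.

Let $S=\bigsqcup_iS_i\times\{i\}$ have size at most $d^{-1-\delta}|G|$. For each $l$, the set $\bigcup_iS_i\times A_{il}$ has $k|S|$ elements and lies in $(\bigcup_iS_i)\times A$. Its defect is therefore at most $d^{1-c\delta}|S|$. So $S$ has at least
$$b\,(k-d^{1-c\delta})|S|=(1-ab\,d^{-c\delta})\,bk|S|$$
neighbours. The other side is handled in the same way, using the partition of $A$ into the sets $A_{il}^{-1}$. ∎
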